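\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{A characterization of the domains that satisfy the scale-invariant boundary Harnack principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a domain satisfies the scale-invariant boundary Harnack principle if and only if it is (inner) uniform once the distance to the boundary is replaced by the median distance that the diffusion travels before it leaves the domain. For the ambient metric and the inner diameter metric, nothing is assumed about the domain. The underlying space may be a fractal and the diffusion need not be symmetric. Under the capacity density condition it follows that the principle is equivalent to (inner) uniformity, without the John hypothesis of earlier converse theorems. On an arbitrary domain, the principle is stable under bounded perturbations of the Dirichlet form.
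\end{abstract}

\section*{Introduction}

Consider two positive harmonic functions on a domain which vanish on the boundary inside a ball. The scale-invariant boundary Harnack principle says that their ratio is constant, up to a bounded factor, in a proportionally smaller ball, with a bound independent of the ball. In this paper we determine the domains on which it holds.

Many sufficient conditions are known. After the work of Ancona, Dahlberg and Wu on Lipschitz domains (\cite{Anc78,Dah77,Wu78}), the principle was obtained for uniform domains in $\R^n$ by Aikawa (\cite{Aik01}), and for inner uniform domains by Aikawa, Lundh and Mizutani (\cite{ALM03}). It was carried over to Dirichlet spaces with Gaussian heat kernel bounds in \cite{GSC11,LSC14}. Lierl (\cite{Lie15}) proved it for inner uniform domains in geodesic spaces with sub-Gaussian heat kernel bounds, and that theorem is our starting point. Barlow and Murugan (\cite{BM19}) replaced the heat kernel bounds by the elliptic Harnack inequality, and Chen (\cite{Che24}) treated uniform domains in non-geodesic spaces. Most recently, Hara covered axiomatic classes of supersolutions (\cite{Har26a}) and $p$-harmonic functions (\cite{Har26b}) on uniform domains. In all of these extensions the domain is uniform or inner uniform.

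Less is known about necessity. Aikawa (\cite{Aik04}) showed that the principle characterizes (inner) uniformity among John domains in $\R^n$ that satisfy the capacity density condition. The converse theorem in \cite{Har26b} has the same two hypotheses. For general domains uniformity is not necessary: one may remove a polar set, and \cite{Har26b} contains a non-uniform John domain, not obtained in this way, on which the principle holds. Under an interior corkscrew condition and further assumptions on Green's function, the principle is equivalent to a $3G$ inequality (\cite{Han05,GMSC24}).

Our aim is a condition that is necessary and sufficient with no a priori information about the domain. Let $Z$ be a diffusion on a metric space $(X,d)$, let $\Omega\subsetneq X$ be a domain, and write $\tau_U$ for the exit time from $U$. For $\eta\in(0,1)$ we set
\[
\delta_\eta(x)=\sup\big\{r>0:\PP_x(\tau_\Omega<\tau_{B(x,r)})\le\eta\big\},\qquad x\in\Omega .
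\]
The probability here is the harmonic measure of $\partial\Omega\cap B(x,r)$ in $\Omega\cap B(x,r)$. We always have $\delta_\eta(x)\ge\delta(x):=d(x,X\setminus\Omega)$. Lengths of this kind are familiar: compare the capacitary width in \cite{Aik01}, and the Brownian exit distance used for Hardy inequalities in \cite{CXYYZ26}.

Let $\rho$ be one of three metrics on $\Omega$: the ambient metric $d$, the inner diameter metric $\rho_\Omega$, or the inner length metric $d_\Omega$. We say that $\Omega$ satisfies $\mathrm U_\eta(\rho)$ if there is $A\ge1$ such that any $x,y\in\Omega$ are joined by a curve $\gamma$ in $\Omega$ with
\begin{equation}\label{eq:U}
\diam\gamma\le A\rho(x,y),\qquad \delta_\eta(z)\ge A^{-1}\min\{\rho(x,z),\rho(z,y)\}\quad\forall z\in\gamma .
\end{equation}
We say that $\Omega$ satisfies $\mathrm{BHP}(\rho)$ if there are $A_0,A_1\in(1,\infty)$ and $R>0$, with $R=\infty$ if $\Omega$ is unbounded, such that
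\begin{equation}\label{eq:BHP}
u(x)v(x')\le A_1u(x')v(x)\qquad\forall x,x'\in B_\rho(\xi,r)
\end{equation}
whenever $\xi$ is a boundary point of $\Omega$ in its $\rho$-completion, $0<r<R$, and $u,v$ are non-negative harmonic functions on $B_\rho(\xi,A_0r)$ with Dirichlet boundary condition along the boundary of $\Omega$. Our main result is the following.

\begin{maintheorem}\label{thm:main}
Let $(X,d)$ be a complete doubling metric space with path connected balls. Let $Z$ be a diffusion on $X$ that satisfies the elliptic Harnack inequality \emph{EHI} and the hitting estimate \emph{HIT}. Let $\Omega\subsetneq X$ be any domain, and let $\rho=d$ or $\rho=\rho_\Omega$. Then the following are equivalent:
\begin{enumerate}
\item $\Omega$ satisfies $\mathrm{BHP}(\rho)$.
\item $\Omega$ satisfies $\mathrm U_\eta(\rho)$ for some $\eta\in(0,1)$.
\item $\Omega$ satisfies $\mathrm U_\eta(\rho)$ for every $\eta\in(0,1)$.
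\end{enumerate}
If $X$ is geodesic, the same holds for $\rho=d_\Omega$ under the tightness condition \emph{(T)} of Definition \ref{def:T}.
\end{maintheorem}

The equivalence is quantitative. The hypotheses on $X$ and $Z$ hold in the setting of \cite{Lie15}. Condition (T) holds for every inner uniform domain, so Theorem \ref{thm:main} contains the main theorem of \cite{Lie15}. It also holds under the capacity density condition, and for Brownian motion on every domain in $\R^n$ (Proposition \ref{prop:T}). We do not characterize $\mathrm{BHP}(d_\Omega)$ when (T) fails, and we do not treat nonlinear equations.

To our knowledge, Theorem \ref{thm:main} and the following consequences are new already in $\R^n$. Under the capacity density condition, the boundary Harnack principle is equivalent to (inner) uniformity, so the John hypothesis can be removed from Aikawa's theorem. For example, a bounded simply connected planar domain satisfies $\mathrm{BHP}(d)$ exactly when it is a quasidisk, and a domain in the Sierpinski gasket satisfies the conclusion of Lierl's theorem exactly when it is inner uniform. Further, an arbitrary domain in $\R^n$ satisfies the principle for the Laplacian if and only if it does so for one, and then for every, symmetric uniformly elliptic operator in divergence form.

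In Section \ref{sec:harm} we define harmonic functions, and in Section \ref{sec:hyp} we state the hypotheses on the space. Section \ref{sec:exit} contains estimates for $\delta_\eta$. Its main result, Proposition \ref{prop:improve}, allows us to lower the parameter $\eta$. Theorem \ref{thm:main} is proved in Section \ref{sec:BHP}. For sufficiency we adapt two known tools: the box argument of Bass and Burdzy (\cite{BB91}, see also \cite{Aik01}), and the proof of the Carleson estimate by a growth lemma (see, e.g., \cite{DS20,Har26a}). For necessity the key step is Proposition \ref{prop:cork}, which extracts a corkscrew condition from the boundary Harnack principle alone. Applications are given in Section \ref{sec:app}.

\section{Diffusions and harmonic functions}\label{sec:harm}

\subsection{The space and the metrics on a domain}

Throughout, $(X,d)$ is a complete metric space with more than one point whose open balls $B(x,r)$ are path connected. We assume that it is doubling, that is, each ball is covered by a bounded number of balls of half the radius. Closed balls $\overline B(x,r)$ are then compact. Diameters are always taken with respect to $d$.

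We will often shorten chains by \emph{loop erasure}. Suppose a finite sequence is covered by $N$ sets. Pass from its first term to the last term that lies in the same set, then to the next term, and repeat. This gives a subsequence with the same endpoints and at most $2N$ terms. In particular, two points of a connected set of diameter at most $Ms$ are linked by a chain of at most $N(M)$ points of that set, with consecutive distances less than $s$.

Let $\Omega\subsetneq X$ be a domain, that is, a non-empty connected open set. Let $\rho_\Omega(x,y)$ be the infimum of the diameters of the curves in $\Omega$ from $x$ to $y$. When $X$ is geodesic, let $d_\Omega(x,y)$ be the infimum of their lengths. Then $d\le\rho_\Omega\le d_\Omega$. Each of these metrics is at most $2d(x,y)$ when $d(x,y)<\delta(x)$, so they induce the same topology on $\Omega$.

We fix $\rho\in\{d,\rho_\Omega,d_\Omega\}$. Let $\widetilde\Omega$ be the completion of $(\Omega,\rho)$, and for $\xi\in\widetilde\Omega$ let $B_\rho(\xi,r)=\{z\in\Omega:\rho(\xi,z)<r\}$. In \eqref{eq:BHP}, $\xi$ ranges over $\widetilde\Omega\setminus\Omega$.

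\subsection{Harmonic functions}

By a diffusion we mean a conservative strong Markov process $((Z_t)_{t\ge0},(\PP_x)_{x\in X})$ with continuous paths. We write $\tau_U=\inf\{t\ge0:Z_t\notin U\}$ and $\sigma_F=\inf\{t\ge0:Z_t\in F\}$. The process is \emph{alive} at time $t$ if $t<\tau_\Omega$. It continues to move after $\tau_\Omega$.

For open sets $W\subset V\subset\Omega$ we write $W\Subset V$ if $\rho(W,\Omega\setminus V)>0$.

\begin{definition}
Let $V\subset\Omega$ be bounded and open. The class $\HH(V)$ of non-negative harmonic functions on $V$ with Dirichlet boundary condition consists of the measurable $u:V\to[0,\infty)$ such that
\begin{equation}\label{eq:mv}
u(x)=\EE_x[u(Z_{\tau_W});\tau_W<\tau_\Omega]\qquad\forall W\Subset V,\ x\in W.
\end{equation}
\end{definition}

By the strong Markov property, $\tau_W$ may be replaced in \eqref{eq:mv} by any smaller stopping time. Moreover, $x\mapsto\EE_x[f(Z_{\tau_V});\tau_V<\tau_\Omega]$ is in $\HH(V)$ for every bounded measurable $f\ge0$.

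\section{Hypotheses on the underlying space}\label{sec:hyp}

We assume that there is $C_H\ge2$ such that, for all $x\in X$, $0<r<\frac14\diam X$ and Borel sets $E$,
\begin{align}
\PP_y(Z_{\tau_{B(x,2r)}}\in E)&\le C_H\,\PP_z(Z_{\tau_{B(x,2r)}}\in E)&&\forall y,z\in B(x,r),\tag{EHI}\\
\PP_y(\sigma_{\overline B(x,r)}<\tau_{B(x,C_Hr)})&\ge C_H^{-1}&&\forall y\in B(x,2r).\tag{HIT}
\end{align}
For instance, both hold for $\sum a_{ij}\partial_i\partial_j$ on $\R^n$ with continuous uniformly elliptic coefficients, by \cite{KS80} and a radial barrier.

Applying EHI to $u-\inf u$ and $\sup u-u$ gives the usual decay of oscillation. Hence bounded functions with the mean value property on small balls are continuous. We use this for hitting probabilities without further comment.

\begin{lemma}\label{lem:hit}
\begin{enumerate}
\item For $\eps\in(0,1)$ there is $c(\eps)>0$ such that, for $r\le2\diam X$ and $y,z\in B(x,r)$,
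\[ \PP_y(\sigma_{\overline B(z,\eps r)}<\tau_{B(x,2r)})\ge c(\eps). \]
\item From any point of $\Omega$, any non-empty open subset of $\Omega$ is reached alive with positive probability.
\item If $r<\frac12\diam X$, then $\tau_{B(x,r)}<\infty$ almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), link $y$ to $z$ by a bounded number of points of $B(x,r)$ with consecutive distances less than $s=\eps r/(10C_H)$, and apply HIT with radius $s$ at each of them in turn. For (ii), do the same along a curve in $\Omega$, with $s$ small. In (iii) there is a ball disjoint from $B=B(x,r)$, so $\inf_{y\in B}\PP_y(\tau_B<\infty)>0$ by (i). L\'evy's zero-one law gives the claim.
\end{proof}

Next we relate this framework to that of \cite{Lie15}. There $(X,d)$ is geodesic and $(\e,\F)$ is a symmetric strongly local regular Dirichlet form on $L^2(X,\mu)$. The measure is doubling (VD), and the heat kernel satisfies the bounds w-HKE($\Psi$), namely a sub-Gaussian upper bound and a near-diagonal lower bound with space-time scaling $\Psi$. Let $\F^0(\Omega)$ be the space of functions in $\F$ that vanish quasi-everywhere (q.e.) outside $\Omega$. A weakly harmonic function on $V$ satisfies the weak Dirichlet boundary condition if on each $W\Subset V$ it agrees with an element of $\F^0(\Omega)$.

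\begin{proposition}\label{prop:MMD}
In a geodesic Dirichlet space with \emph{VD} and \emph{w-HKE($\Psi$)}, the associated diffusion satisfies \emph{EHI} and \emph{HIT}. Moreover, $\mathrm{BHP}(\rho)$ holds for the classes $\HH(V)$ if and only if it holds for non-negative weakly harmonic functions with weak Dirichlet boundary condition.
\end{proposition}

\begin{proof}
We use the following facts from \cite[Sections 2 and 3.3]{Lie15}. The diffusion is conservative and can be started at every point. Harmonic measure is a continuous weakly harmonic function of the starting point, and non-negative weakly harmonic functions satisfy the elliptic Harnack inequality. For some $\epsilon,c>0$, the Dirichlet heat kernel of $B(x,s)$ at time $\Psi(s)$ is at least $c/\mu(B(x,s))$ on $B(x,\epsilon s)\times B(x,\epsilon s)$. Chaining along geodesics gives EHI. Integrating the heat kernel bound over $B(x,r)$, with $s=2r/\epsilon$, gives HIT.

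Let $V$ be a small $\rho$-ball and let $u\ge0$ be continuous and weakly harmonic on $V$, with weak Dirichlet boundary condition. Given $W\Subset W'\Subset V$, choose a quasi-continuous $u^\sharp\in\F^0(\Omega)$ equal to $u$ q.e.\ on $W'$. It is $\e$-orthogonal to $\F^0(W)$, so $u^\sharp(x)=\EE_x[u^\sharp(Z_{\tau_W})]$ q.e.\ by \cite[Theorem 4.6.5]{FOT}. Thus \eqref{eq:mv} holds q.e.\ in $W$. By EHI its right hand side is locally bounded and continuous, so $u\in\HH(V)$.

Conversely, let $W=B_\rho(\xi,A_0r)$ and $\omega_x=\PP_x(Z_{\tau_W}\in\cdot\,,\tau_W<\tau_\Omega)$. For $0\le f\in\F\cap C_c(\Omega)$, the same theorem shows that $x\mapsto\int f\,d\omega_x$ is in $\F^0(\Omega)$ and is weakly harmonic on $W$. Suppose \eqref{eq:BHP} holds for such functions. By regularity and approximation in $L^1(\omega_x+\omega_{x'})$, it then holds for all non-negative integrable data $f$, and hence for $\HH(B_\rho(\xi,2A_0r))$.
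\end{proof}

\section{Estimates for the exit distance}\label{sec:exit}

\subsection{Notation and first properties}

In this section all radii are at most $\frac1{100}\diam X$. For $x\in X$ and $z\in\Omega$ set
\[
k(x,r)=\PP_x(\tau_\Omega<\tau_{B(x,r)}),\qquad e(z,r)=\PP_z(\tau_{B_\rho(z,r)}<\tau_\Omega).
\]
The function $k$ equals $1$ outside $\Omega$ and is non-decreasing and left-continuous in $r$. The function $e$ is non-increasing in $r$. For $\eta\in(0,1)$ let
\[
\Omega_\eta(r)=\{x:k(x,r)\le\eta\}=\{x\in\Omega:\delta_\eta(x)\ge r\}.
\]
This set contains $\{\delta\ge r\}$. It is relatively closed in $\Omega$: for $r'<r$ and $x'$ near $x$ we have $k(x',r)\ge\PP_{x'}(\tau_\Omega<\tau_{B(x,r')})$, and the right hand side is continuous in $x'$.

\begin{definition}\label{def:T}
Condition (T) holds if for each $a>0$ there is $\Lambda=\Lambda(a)\ge1$ such that, for all $z\in\Omega$ and all $r$,
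\[
\PP_z\big(\rho(z,Z_t)\ge\Lambda r\text{ for some }t\le\tau_{B(z,r)}\text{ with }t<\tau_\Omega\big)\le a .
\]
\end{definition}

If $\rho\le C\rho_\Omega$, the event is empty for $\Lambda=3C$. So (T) is automatic for $\rho=d$ and $\rho=\rho_\Omega$. We assume (T) in Sections \ref{sec:exit} and \ref{sec:BHP}. Constants may always depend on the doubling constant, on $C_H$ and on the function $\Lambda$.

\begin{lemma}\label{lem:decay}
For $\theta\in(0,1)$ there is $c=c(\theta)>0$ such that, for $x\in\Omega$ and $\tau=\tau_{B_\rho(x,t)}$,
\[
\PP_x\big(\tau<\tau_\Omega,\ \tau\le\sigma_{\Omega_\theta(s)}\big)\le2\exp(-ct/s).
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\Lambda(\theta/2)$. If $z\in\Omega\setminus\Omega_\theta(s)$, then
$e(z,\Lambda s)\le\theta/2+1-k(z,s)\le1-\theta/2$.
On the event in question, the process completes alive $\lfloor t/(\Lambda s)\rfloor$ successive displacements of $\rho$-size $\Lambda s$, each starting outside $\Omega_\theta(s)$. Apply the strong Markov property.
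\end{proof}

A point of $\Omega_\eta(s)$ may be arbitrarily close to the boundary. The following sets take the place of interior balls around it:
\begin{equation}\label{eq:F}
F_{\eta,\kappa}(p,s)=\{z\in\Omega_\eta(s/2):\rho(p,z)\le\kappa s\}.
\end{equation}
They are relatively closed in $\Omega$.

\begin{lemma}\label{lem:F}
For $\kappa\in(0,\frac12)$ there is $c_\kappa\in(0,1)$, independent of $\eta$, such that for $p\in\Omega_{\eta/2}(s)$, $\kappa s\le t\le s$ and $x\in B(p,t)$,
\[
\PP_x(\sigma_{F_{\eta,\kappa}(p,s)}<\tau_{B(p,2t)})\ge c_\kappa .
\]
\end{lemma}

\begin{proof}
Let $t'=\kappa s/\Lambda(1/4)$ and $\tau=\tau_{B(p,t')}$. Since $B(Z_\tau,s/2)\subset B(p,s)$,
\[
\eta/2\ge k(p,s)\ge\eta\,\PP_p\big(\tau_\Omega\le\tau\text{ or }Z_\tau\notin\Omega_\eta(s/2)\big).
\]
Together with (T) this gives $\PP_p(Z_\tau\in F_{\eta,\kappa}(p,s))\ge1/4$. By EHI, the same probability is at least $1/(4C_H)$ from every point of $\overline B(p,t'/4)$. Lemma \ref{lem:hit}(i) bounds from below the probability of reaching this ball from $x$ before leaving $B(p,2t)$.
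\end{proof}

For the rest of the paper, $\theta_0=1/(4C_H)$.

\begin{lemma}\label{lem:link}
If $x,y\in\Omega_{\theta_0\eta}(r)$ and $d(x,y)<r/8$, then $x$ and $y$ are joined by a curve in $\Omega_\eta(r/4)\cap B(x,r/2)$.
\end{lemma}

\begin{proof}
Let $v(z)=\PP_z(\tau_\Omega<\tau_{B(x,3r/4)})$ and $U=\{z\in\Omega\cap B(x,r/2):v(z)<\eta\}$. Then $U$ is open, $U\subset\Omega_\eta(r/4)$, and $v(x),v(y)\le\theta_0\eta$. Let $\tau=\tau_{B(x,r/4)}$. On $\{\tau_U\le\tau\}$ we have $v(Z_{\tau_U})\ge\eta$. Hence this event has probability at most $\theta_0$ under both $\PP_x$ and $\PP_y$.

Let $D$ be the component of $U$ that contains $x$. By EHI,
\[ \PP_y(Z_\tau\in D)\ge C_H^{-1}\PP_x(Z_\tau\in D)\ge(1-\theta_0)/C_H>\theta_0. \]
So some path from $y$ stays in $U$ up to time $\tau$ and ends in $D$. Thus $y\in D$.
\end{proof}

The space $(\Omega,\rho)$ need not be doubling. The next lemma shows that its part where the process has a fair chance to survive can be covered as if it were.

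\begin{lemma}\label{lem:cover}
For $a\in(0,1)$ and $M\ge1$ there is $N$ such that every set $\{z\in\Omega\cap B(x,Mt):e(z,t)\ge a\}$ is a union of at most $N$ sets of $\rho$-diameter at most $t/2$.
\end{lemma}

\begin{proof}
By doubling it suffices to find $\eps=\eps(a)$ such that $e(z,t),e(z',t)\ge a$ and $d(z,z')<\eps t$ imply $\rho(z,z')\le t/2$. Let $t'=t/(4\Lambda(a/2))$ and $B_i=B(z,4^{-i}t')$. Fix $n$ with $(1-\frac1{2C_H})^n<a/2$, and choose $\eps$ so that $z'\in B_{2n+1}$.

Suppose $\rho(z,z')>t/2$. Then the sets $O_w=B_\rho(w,t/4)$, $w\in\{z,z'\}$, are disjoint. Since $B_1\subset B(w,t')$, condition (T) gives
\begin{equation}\label{eq:stay}
\PP_w(\tau_{B_1}<\tau_{O_w})\ge a/2,\qquad w\in\{z,z'\}.
\end{equation}
For each $i\in\{1,\dots,2n\}$, disjointness gives $\PP_z(Z_{\tau_{B_i}}\notin O_w)\ge1/2$ for at least one $w$. One choice of $w$ works for $n$ indices $i$. For these, EHI gives $\PP_y(Z_{\tau_{B_i}}\notin O_w)\ge1/(2C_H)$ for all $y$ in the closure of $B_{i+1}$. By the strong Markov property, $\PP_w(\tau_{B_1}<\tau_{O_w})\le(1-\frac1{2C_H})^n$. This contradicts \eqref{eq:stay}.
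\end{proof}

\subsection{Lowering the parameter}

We call $y\in X$ \emph{$(\theta,\eps)$-blocked at scale $s$} if $B(y,\eps s)\cap\Omega_\theta(s)=\emptyset$. The set of such points is closed.

\begin{lemma}\label{lem:blocked}
For $a,\theta,\eps\in(0,1)$ there is an integer $L=L(a,\theta,\eps)$ with the following property. If $k(w,r)\le1-a$ and $s_j=8^{-j}r$, then there are at most $L$ integers $j\ge1$ for which $B(w,s_j)$ contains a point that is $(\theta,\eps)$-blocked at scale $s_j$.
\end{lemma}

\begin{proof}
Let $y\in B(w,s_j)$ be such a point. From any point of $\overline B(w,s_j)$, the process reaches $\overline B(y,\eps s_j/2)$ before leaving $B(w,4s_j)$ with probability at least $c=c(\eps/4)$. From there it visits $X\setminus\Omega$ before moving a distance $s_j$ with probability at least $\theta$. So, given the past at time $\tau_{B(w,s_j)}$, the process visits $X\setminus\Omega$ during $[\tau_{B(w,s_j)},\tau_{B(w,s_{j-1})})$ with probability at least $c\theta$. If there are $n$ such integers $j$, then $a\le(1-c\theta)^n$.
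\end{proof}

\begin{proposition}\label{prop:improve}
For $\alpha\in[\frac12,1)$ and $\eta\in(0,1)$ there is $\eps\in(0,1)$ with the following property. Let $\gamma$ be a curve in $X$ with endpoints $x,y\in\Omega_{\theta_0\eta}(r)$, such that $d(z,\Omega_\alpha(r))<\eps r$ for all $z\in\gamma$. Then $x$ and $y$ are joined by a curve in $\Omega_\eta(\eps r)$ that stays within distance $r$ of $\gamma$.
\end{proposition}

\begin{proof}
Let $a=1-\alpha$, $\theta=\theta_0\eta$ and $s_j=8^{-j}r$. Let $\Theta_j$ be the set of points that are $(\theta,\frac1{50})$-blocked at scale $s_j$, and let $T_j=\sigma_{\Theta_j}$.

\emph{Step 1: at most scales, surviving paths avoid the blocked points.} Fix $z\in\Omega_\alpha(r)$. Let $B=B(z,r)$, $\tau=\tau_{B(z,r/4)}$ and $v(w)=\PP_w(\tau_B\le\tau_\Omega)$. Then $v$ is continuous on $\Omega\cap B$ and $v(z)\ge a$. Let
\[
S=\inf\{t<\tau_{\Omega\cap B}:v(Z_t)\le a/4\},\qquad\inf\emptyset=\infty .
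\]
Under $\PP_z$ we have $v(Z_S)=a/4$ whenever $S<\infty$. We claim that
\begin{equation}\label{eq:S}
S<\tau_\Omega\quad\text{almost surely on }\{\tau_\Omega<\tau_B\}.
\end{equation}
Indeed, let $\tau_n$ be the exit times from an exhaustion of $\Omega\cap B$ by relatively compact open sets. By path continuity, $\{\tau_B\le\tau_\Omega\}=\{\lim_nZ_{\tau_n}\notin B\}$. The conditional probability of this event at time $\tau_n$ is $v(Z_{\tau_n})$. By martingale convergence, $v(Z_{\tau_n})\to0$ on the complementary event, which proves \eqref{eq:S}.

Let $\mathcal A=\{\tau<S\}$. By \eqref{eq:S}, $\tau<\tau_\Omega$ on $\mathcal A$. Since $a\le v(z)\le\PP_z(\mathcal A)+a/4$, we have $\PP_z(\mathcal A)\ge3a/4$.

Let $j\ge2$. On $\{T_j\le\tau,\,T_j<S\}$ the process is alive at time $T_j$, and $k(Z_{T_j},s_j)>\theta$. So with conditional probability at least $\theta$ it leaves $\Omega$ before leaving $B(Z_{T_j},s_j)$. In that case $Z_S\in B(Z_{T_j},s_j)$, by \eqref{eq:S}. Hence
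\[
\theta\,\PP_z(\mathcal A,\,T_j\le\tau)\le\PP_z\big(S<\infty,\ Z_S\in B(z,r/2),\ B(Z_S,s_j)\cap\Theta_j\ne\emptyset\big).
\]
If $Z_S\in B(z,r/2)$, then $k(Z_S,r/8)\le1-v(Z_S)=1-a/4$. By Lemma \ref{lem:blocked}, at most $L(\frac a4,\theta,\frac1{50})$ of the events on the right occur simultaneously. Therefore
\begin{equation}\label{eq:packing}
\sum_{j\ge2}\PP_z(\mathcal A,\,T_j\le\tau)\le\theta^{-1}L(\tfrac a4,\theta,\tfrac1{50}).
\end{equation}
Call $j\ge2$ \emph{regular for $z$} if
\[
\PP_z(\mathcal A,\,T_j\le\tau)\le a/8\quad\text{and}\quad\PP_z(\mathcal A,\,\tau\le\sigma_{\Omega_\theta(s_j)})\le a/8 .
\]
By \eqref{eq:packing} and Lemma \ref{lem:decay} for the metric $d$, there is an integer $L'=L'(\alpha,\eta)$ such that all but at most $L'$ indices are regular for $z$. Note that $z\notin\Theta_j$ if $j$ is regular for $z$.

\emph{Step 2: attaching a component to each point.} Let $J=2L'+2$, define $\eps$ by $\eps r=s_J/150$, and set
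\[ G=\{w\in\Omega_\eta(\eps r):d(w,\gamma)<r\}. \]
Suppose $2\le j\le J$, $w\notin\Theta_j$ and $d(w,\gamma)<r/2$. By Lemma \ref{lem:link}, the non-empty set $\Omega_\theta(s_j)\cap B(w,s_j/20)$ lies in a single path component of $G$, which we denote by $C_j(w)$. For two such points,
\begin{equation}\label{eq:locconst}
C_j(w)=C_j(w')\quad\text{if }d(w,w')<s_j/50,
\end{equation}
because $B(w',s_j/50)$ meets $\Omega_\theta(s_j)$ and is contained in $B(w,s_j/20)$.

Now let $z\in\Omega_\alpha(r)$ with $d(z,\gamma)<\eps r$, and let $j<j'\le J$ be regular for $z$. With $\PP_z$-probability at least $3a/4-3a/8>0$, the path $Z[0,\tau]$ avoids $\Theta_j\cup\Theta_{j'}$ and contains a point $w\in\Omega_\theta(s_j)\subset\Omega_\theta(s_{j'})$. By \eqref{eq:locconst}, both $C_j$ and $C_{j'}$ are constant along such a path. Since $w\in C_j(w)\cap C_{j'}(w)$, we get $C_j(z)=C_{j'}(z)$. Denote this common component by $C(z)$.

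By the hypothesis on $\gamma$, there are points $x=z_0,z_1,\dots,z_n=y$ in $\Omega_\alpha(r)$ with $d(z_i,\gamma)<\eps r$ and $d(z_i,z_{i+1})<3\eps r=s_J/50$. One of the $2L'+1$ indices $2,\dots,J$ is regular for both $z_i$ and $z_{i+1}$. So $C(z_i)=C(z_{i+1})$ by \eqref{eq:locconst}. Finally, $x\in C(x)$ and $y\in C(y)$, because $x,y\in\Omega_\theta(s_j)$ for all $j$.
\end{proof}

\section{Boundary Harnack principle}\label{sec:BHP}

\subsection{Reduction to a condition at one scale}

\begin{definition}
$\Omega$ satisfies $\mathrm{CJ}(\rho)$ if for every $\eta\in(0,1)$ there is $\theta\in(0,\eta]$ with the following corkscrew and joining properties.
\begin{itemize}
\item[(C)] There is $\eps>0$ such that $B_\rho(x,r)\cap\Omega_\theta(\eps r)\neq\emptyset$ for all $x\in\Omega$ and all finite $0<r\le\diam\Omega$.
\item[(J)] For every $M\ge1$ there is $\eps>0$ such that, if $r\le\eps\diam\Omega$, any $x,y\in\Omega_\theta(r)$ with $\rho(x,y)\le Mr$ are joined by a curve in $\Omega_\eta(\eps r)$ of diameter at most $r/\eps$.
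\end{itemize}
\end{definition}

Theorem \ref{thm:main} is an immediate consequence of the next result.

\begin{theorem}\label{thm:CJ}
\begin{enumerate}
\item If $\mathrm U_\alpha(\rho)$ holds for some $\alpha\in(0,1)$, then $\mathrm{CJ}(\rho)$ holds.
\item $\mathrm{CJ}(\rho)$ implies $\mathrm U_\eta(\rho)$ for every $\eta\in(0,1)$.
\item $\mathrm{CJ}(\rho)$ implies $\mathrm{BHP}(\rho)$, with $R$ a fixed multiple of $\diam\Omega$.
\item $\mathrm{BHP}(\rho)$ implies $\mathrm{CJ}(\rho)$.
\end{enumerate}
\end{theorem}

In each part, $c$ and $C$ denote positive constants that may depend on the constants in the hypothesis. In (iv) these include $R/\diam\Omega$ if $\Omega$ is bounded. We write $f\asymp g$ for $cg\le f\le Cg$. Parts (iii) and (iv) are proved in Sections \ref{ssec:suff} and \ref{ssec:nec}.

\begin{lemma}\label{lem:chain}
Assume \emph{(C)} for some $\theta\in(0,1)$. For $M\ge1$ there is $N$ such that, for $r\le\diam\Omega$, the endpoints of any curve $\gamma\subset\Omega$ with $\diam\gamma\le Mr$ are linked by at most $N$ points of $\gamma$ with consecutive $\rho$-distances less than $r$. In particular, $\rho\le C\rho_\Omega$.
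\end{lemma}

\begin{proof}
We may take $\eps\le1/100$ in (C). Each point of $\gamma$ is within $\rho$-distance $r/4$ of a point $z\in\Omega_\theta(\eps r/4)$, and $e(z,\eps r/8)\ge1-\theta$. By Lemma \ref{lem:cover}, $\gamma$ is covered by a bounded number of sets of $\rho$-diameter less than $r$. Apply loop erasure to a fine partition of $\gamma$. For the last assertion take $r=\diam\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CJ}(i)]
We may assume $\alpha\ge1/2$, and $A\ge100$ in \eqref{eq:U}. Given $\eta$, let $\theta=\theta_0\eta$.

To prove (C), choose $y\in\Omega$ with $\rho(x,y)>r/3$. On a curve from $x$ to $y$ given by $\mathrm U_\alpha(\rho)$, choose $z$ with $\rho(x,z)=r/6$. Then $z\in\Omega_\alpha(2t)$ with $t=r/(12A)$, so $e(z,t)\ge1-\alpha$. If $\eps$ is small, Lemma \ref{lem:decay} shows that $B_\rho(z,t)\subset B_\rho(x,r)$ meets $\Omega_\theta(\eps r)$.

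Now let $x,y$ be as in (J) and let $\gamma$ be a curve between them given by $\mathrm U_\alpha(\rho)$. Let $\eps_1$ be the constant of Proposition \ref{prop:improve} and let $L=L(\frac12,\frac12,\eps_1/A)$. By Lemma \ref{lem:blocked} there is $s=8^{-j}r$ with $1\le j\le2L+1$ such that no point of $B(x,s)\cup B(y,s)$ is $(\frac12,\eps_1/A)$-blocked at scale $s$. So the points of $\gamma$ in these two balls are at distance less than $\eps_1s/A$ from $\Omega_{1/2}(s)\subset\Omega_\alpha(s/A)$. The other points of $\gamma$ belong to $\Omega_\alpha(s/A)$. Proposition \ref{prop:improve} at scale $s/A$ gives a curve from $x$ to $y$ in $\Omega_\eta(\eps_1s/A)$ of diameter at most $(AM+2)r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CJ}(ii)]
Let $x\ne y$ and $r_j=2^{-j}\min\{\rho(x,y),c\diam\Omega\}$, with $c$ small. By (C), choose $x_j\in B_\rho(x,r_j)$ and $y_j\in B_\rho(y,r_j)$ in $\Omega_\theta(\eps r_j)$. By (J), $x_j$ and $x_{j+1}$ are joined by a curve in $\Omega_\eta(cr_j)$ of diameter at most $Cr_j$. The same holds for $y_j$ and $y_{j+1}$.

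The points $x_0$ and $y_0$ are joined by a curve in $\Omega_\eta(cr_0)$ of diameter at most $Cr_0$. If $r_0=\rho(x,y)$, this is (J). Otherwise, link $x$ to $y$ by finitely many points of $\Omega$ with consecutive $\rho$-distances less than $r_0$. Apply (C) at each of them and (J) to consecutive pairs. The resulting curve has diameter at most $\diam\Omega\le Cr_0$.

Concatenating all pieces and adding the endpoints gives a curve in $\Omega$ from $x$ to $y$ of diameter at most $Cr_0$. On a piece with index $j$ we have $\delta_\eta(z)\ge cr_j$, and $\min\{\rho(x,z),\rho(z,y)\}\le Cr_j$ because $\rho\le C\rho_\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:CJ}(iii)}\label{ssec:suff}

If $\rho=d_\Omega$, then $\rho\asymp\rho_\Omega$ by Lemma \ref{lem:chain}. Both CJ and BHP are unchanged when $\rho$ is replaced by a comparable metric, so we may assume $\rho\le\rho_\Omega$.

Let $\kappa=1/50$ and $\eta=\min\{c_\kappa/4,1/8\}$. Let $\theta\le\eta$ be given by $\mathrm{CJ}(\rho)$, and let $\eps<1$ be the constant in (C). Fix $\xi\in\widetilde\Omega\setminus\Omega$, $r<\diam\Omega/(100A_0)$ and $u\in\HH(B_\rho(\xi,A_0r))$. All curves and balls below lie in $B_\rho(\xi,Cr)$ with $C$ independent of $A_0$, and we take $A_0$ much larger than $C$.

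We will find a number $m=m(u)\ge0$ such that
\begin{equation}\label{eq:profile}
u(x)\asymp m\,\PP_x(\tau_{B_\rho(\xi,2r)}<\tau_\Omega)\qquad\forall x\in B_\rho(\xi,r).
\end{equation}
This implies \eqref{eq:BHP}. It suffices to treat bounded $u$. Indeed, on $W=B_\rho(\xi,A_0r/2)$ the function $u$ is the increasing limit of $\EE_x[(u\wedge n)(Z_{\tau_W});\tau_W<\tau_\Omega]$, and \eqref{eq:BHP} passes to the limit.

For $p\in\Omega_\eta(s)$ write $F(p,s)=F_{2\eta,\kappa}(p,s)$. This set contains $p$. Let
\[ m(p,s)=\inf_{F(p,s)}u . \]
By (C) there is $o\in B_\rho(\xi,2r)\cap\Omega_\theta(\eps r)$. We set $m=m(o,\eps r)$.

\begin{lemma}\label{lem:m}
There is $\lambda>0$ such that, for $s\le r$ and $x\in\Omega_\theta(s)\cap B_\rho(\xi,3r)$,
\[
c(s/r)^\lambda m\le m(x,s)\le C(r/s)^\lambda m .
\]
\end{lemma}

\begin{proof}
Let $p\in\Omega_\eta(t)$ and $p'\in\Omega_\eta(t')$ with $t/2\le t'\le2t$ and $d(p,p')<t/200$. Every $w\in F(p',t')$ satisfies $d(w,p)<t/20$ and $k(w,t/4)\le2\eta\le c_\kappa/2$. Since $B(p,t/10)\subset B(w,t/4)$, Lemma \ref{lem:F} gives
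\[
\PP_w\big(\sigma_{F(p,t)}<\tau_{B(p,t/10)}\wedge\tau_\Omega\big)\ge c_\kappa/2 .
\]
By \eqref{eq:mv}, $m(p',t')\ge\frac12c_\kappa m(p,t)$. The roles of the two points can be exchanged. Iterating, we see that $m(p,t)$ changes by a bounded factor when $t$ is decreased by a bounded factor. By loop erasure, the same is true when $p$ is moved along a curve in $\Omega_\eta(t)$ of diameter at most $Ct$.

Let $n\ge1$ be minimal with $2^{-n}r\le s$. Put $x_0=o$ and $x_n=x$. For $0<j<n$ choose $x_j\in B_\rho(x,2^{-j}r)\cap\Omega_\theta(\eps2^{-j}r)$. Then $\rho(x_j,x_{j+1})\le6\cdot2^{-j}r$. By (J) and the previous paragraph,
\[ m(x_j,\eps2^{-j}r)\asymp m(x_{j+1},\eps2^{-j-1}r),\qquad m(x,\eps2^{-n}r)\asymp m(x,s). \]
Since $n\le1+\log_2(r/s)$, the lemma follows.
\end{proof}

\begin{lemma}[Carleson estimate]\label{lem:carleson}
We have $u\le Cm$ on $B_\rho(\xi,5r/2)$.
\end{lemma}

\begin{proof}
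Let $q=1-\min\{\theta,1/(2C_H)\}$. We claim that, for $x\in B_\rho(\xi,3r)$ and $s\le r$,
\begin{equation}\label{eq:growth}
u(x)\le q\sup_{B_\rho(x,3s)}u+C(r/s)^\lambda m .
\end{equation}
If $x\notin\Omega_\theta(s)$, this follows by stopping at $\tau_{B(x,s)}$, when the process is alive with probability less than $1-\theta$.

Suppose $x\in\Omega_\theta(s)$. Let $m'>m(x,s)$ and choose $w\in F(x,s)$ with $u(w)\le m'$. Let $\tau=\tau_{B(x,s/4)}$ and $E=\{z\in B_\rho(x,s):u(z)\le4m'\}$. We have $\PP_w(\tau<\tau_\Omega)\ge1-2\eta\ge3/4$, and on this event $Z_\tau\in B_\rho(x,s)$. By \eqref{eq:mv} and Markov's inequality, $\PP_w(Z_\tau\in E)\ge1/2$. By EHI, $\PP_x(Z_\tau\in E)\ge1/(2C_H)$. Hence $u(x)\le4m'+q\sup_{B_\rho(x,3s)}u$, and \eqref{eq:growth} follows from Lemma \ref{lem:m}.

Choose $\beta\in(0,1)$ with $q\beta^{-\lambda}<1$. Let $s_i=(1-\beta)\beta^ir/6$, $t_0=5r/2$ and $t_{i+1}=t_i+3s_i$, so that $t_i<3r$. By \eqref{eq:growth}, the bounded sequence $f_i=\sup_{B_\rho(\xi,t_i)}u$ satisfies $f_i\le qf_{i+1}+C\beta^{-i\lambda}m$. Thus $f_0\le Cm\sum_i(q\beta^{-\lambda})^i$.
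\end{proof}

The upper bound in \eqref{eq:profile} follows from Lemma \ref{lem:carleson} and \eqref{eq:mv}. For the lower bound we use the box argument. Fix $x\in B_\rho(\xi,r)$. For $j\ge0$ let
\[
r_j=(1+2^{-j/2})r,\quad W_j=B_\rho(\xi,r_j),\quad\sigma_j=\sigma_{\Omega_\theta(2^{-j}r)},\quad E_j=\{\sigma_j<\tau_{W_j}\}.
\]
By Lemma \ref{lem:m}, $u(Z_{\sigma_j})\ge c2^{-j\lambda}m$ on $E_j$. Hence $m\,\PP_x(E_j)\le C2^{j\lambda}u(x)$.

The event $E_j$ occurs once $2^{-j}r\le\delta(x)$. Suppose that $\tau_{W_0}<\tau_\Omega$ and that the least $j$ for which $E_j$ occurs is positive. Then after time $\sigma_j$ the process leaves $B_\rho(Z_{\sigma_j},r_{j-1}-r_j)\subset W_{j-1}$ alive, without visiting $\Omega_\theta(2^{1-j}r)$ earlier. By Lemma \ref{lem:decay}, this has conditional probability at most $2\exp(-c2^{j/2})$. Therefore
\[
m\,\PP_x(\tau_{W_0}<\tau_\Omega)\le m\,\PP_x(E_0)+2\sum_{j\ge1}\exp(-c2^{j/2})\,m\,\PP_x(E_j)\le Cu(x).
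\]
This proves \eqref{eq:profile}.\qed

\subsection{Proof of Theorem \ref{thm:CJ}(iv)}\label{ssec:nec}

Assume $\mathrm{BHP}(\rho)$. Let $A_2=9A_0+8$ and $A_3=\max\{A_1,C_H^2\}$. All radii below are at most $c\diam\Omega$, with $c$ small. By Lemma \ref{lem:hit}(ii), the function $z\mapsto\PP_z(\tau_V<\tau_\Omega)$ is then a strictly positive element of $\HH(V)$ for each $\rho$-ball $V$ that occurs.

\begin{lemma}\label{lem:interior}
Let $x\in\Omega$ and $V=B_\rho(x,A_2r)$. For $u,v\in\HH(V)$ and $y,y'\in B_\rho(x,r)$ we have $u(y)v(y')\le A_3u(y')v(y)$. Moreover, $B_\rho(x,r)$ lies in a single component of $V$.
\end{lemma}

\begin{proof}
If $\delta(x)\ge4r$, the inequality follows from EHI. Otherwise, follow a curve in $B(x,4r)$ from $x$ to $X\setminus\Omega$ until it first leaves $\Omega$, using a geodesic if $\rho=d_\Omega$. This defines $\xi\in\widetilde\Omega\setminus\Omega$ with $\rho(x,\xi)\le8r$. Apply \eqref{eq:BHP} on $B_\rho(\xi,9r)$.

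If $y,y'$ were in different components $O,O'$ of $V$, the inequality would fail for $u=h1_O$ and $v=h1_{O'}$, where $h\in\HH(V)$ is strictly positive.
\end{proof}

Given $\eta$, we fix
\[
\kappa=\frac1{16A_2},\qquad\theta=\min\Big\{\theta_0\eta,\frac{\theta_0}4,\frac{c_\kappa}4\Big\},\qquad M_0=\Lambda(c_\kappa/4),\qquad c_1=\frac{c_\kappa}{2A_3}.
\]
Both (C) and (J) will come from the following construction. Let $p\in\Omega_\theta(s)$ and $T\ge M_0s$. Set
\[
V=B_\rho(p,4T),\qquad F=F_{\theta_0/2,\kappa}(p,s),\qquad u(z)=\PP_z(\sigma_F<\tau_V).
\]
Note that $u\in\HH(V\setminus F)$. Let $h\in\HH(V)$ be strictly positive with $h(p)=1$. Define
\[
\psi=\min\{u/h,c_1\},\qquad b=\frac s{4A_2}=4\kappa s,\qquad t(z)=\frac{\max\{\rho(p,z),b/2\}}{2A_2}.
\]

\begin{lemma}\label{lem:psi}
We have $\psi(p)=c_1$. If $\rho(p,z)\le2T$, then $\psi(y)\le A_3\psi(y')$ for all $y,y'\in B_\rho(z,t(z))$.
\end{lemma}

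\begin{proof}
Let $W=B_\rho(p,s/4)$ and $u_1(z)=\EE_z[u(Z_{\tau_W});\tau_W<\tau_\Omega]$. Then $u_1\in\HH(W)$ and $u_1\le u$. Start the process at $p$. By Lemma \ref{lem:F} with $t=s/3$, it visits $F$ between $\tau_W$ and $\tau_{B(p,2s/3)}$ with probability at least $c_\kappa$. The probability that it leaves $\Omega$ before $\tau_{B(p,s)}$ is at most $c_\kappa/4$. By (T), so is the probability that it leaves $V$ alive before that time. Hence $u_1(p)\ge c_\kappa/2$.

Lemma \ref{lem:interior}, applied to $u_1$ and $h$, now gives $u\ge c_1h$ on $B_\rho(p,b)$. So $\psi=c_1$ there, which settles the case $\rho(p,z)<b/2$. If $\rho(p,z)\ge b/2$, then $B_\rho(z,A_2t(z))\subset V\setminus F$, and Lemma \ref{lem:interior} applies to $u$ and $h$.
\end{proof}

We cannot yet iterate Lemma \ref{lem:psi} along an arbitrary curve, because we have no bound on the number of steps. Instead we use a path of the diffusion along which the growth of $h$ compensates for all but logarithmically many steps.

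\begin{proposition}\label{prop:cork}
There are $c,\lambda>0$, independent of $p$, $s$ and $T$, such that some point $z$ with $T\le\rho(p,z)\le2T$ satisfies $u(z)\ge c(s/T)^\lambda$. Consequently, \emph{(C)} holds.
\end{proposition}

\begin{proof}
Start the process at $z_0=p$. Given $z_i$, let $z_{i+1}$ be its position when it next leaves $B_\rho(z_i,t(z_i)/2)$, provided that it is then alive. Stop at the first $n$ with $\rho(p,z_n)\ge T$. Let $\mathcal A$ be the event that there is such an $n$. On $\mathcal A$ the path stays in $B_\rho(p,2T)$ until it stops. Off $\mathcal A$ it stays in this ball until $\tau_\Omega$, since only finitely many steps occur in a compact subinterval of $[0,\tau_\Omega)$. By \eqref{eq:mv},
\[ \EE_p[h(z_n);\mathcal A]=1 . \]

Call a point $z$ \emph{narrow} if $e(z,t(z)/2)<1/A_3$, and \emph{wide} otherwise. Let $\ell_i$ be the number of narrow terms among $z_0,\dots,z_{i-1}$. The sequence $A_3^{\ell_i}1_{\{z_i\text{ is defined}\}}$, stopped at $n$, is a supermartingale. By Fatou's lemma,
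\[ \EE_p[A_3^{\ell_n};\mathcal A]\le1 . \]
Comparing the two displays, we find a realization $z_0,\dots,z_n$ with
\begin{equation}\label{eq:gain}
h(z_n)\ge A_3^{\ell_n}.
\end{equation}

Next we cover the wide points. Let $t_j=2^jb/(4A_2)$ for $j\ge0$. A wide point with $t_j\le t(z)<t_{j+1}$ lies in $B(p,4A_2t_j)$ and satisfies $e(z,t_j/2)\ge1/A_3$. By Lemma \ref{lem:cover}, these points form a bounded number of sets of $\rho$-diameter at most $t_j/4$. So the wide points of $B_\rho(p,T)$ are covered by $N\le C(1+\log(T/s))$ sets. On each of them, $\psi$ varies at most by the factor $A_3$, by Lemma \ref{lem:psi}.

We now erase loops at the wide points. Start with $i=0$. If $z_i$ is narrow, pass to $z_{i+1}$. If $z_i$ is wide, pass to the last $z_{i'}$, $i'<n$, in the same covering set, and then to $z_{i'+1}$. Each covering set is used at most once, so we reach $z_n$ in at most $\ell_n+2N$ moves. Each move changes $\psi$ at most by the factor $A_3$. With \eqref{eq:gain} we obtain
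\[
u(z_n)\ge\psi(z_n)h(z_n)\ge c_1A_3^{-\ell_n-2N}A_3^{\ell_n}\ge c(s/T)^\lambda .
\]
This is the first assertion.

Suppose that $V\cap\Omega_\theta(2s)=\emptyset$. To reach $F$ from $z_n$ within $V$, the process must leave $B_\rho(z_n,T/2)$ alive. Lemma \ref{lem:decay} then gives $u(z_n)\le2\exp(-cT/s)$. This is impossible if $T=M_1s$ with a large constant $M_1$. We have shown that, for $s\le c\diam\Omega$,
\begin{equation}\label{eq:double}
p\in\Omega_\theta(s)\quad\Longrightarrow\quad B_\rho(p,4M_1s)\cap\Omega_\theta(2s)\ne\emptyset .
\end{equation}
Let $x\in\Omega$ and $r\le c\diam\Omega$. Choose $j$ with $s:=2^{-j}r/(4M_1)\le\delta(x)$, so that $x\in\Omega_\theta(s)$. Applying \eqref{eq:double} $j$ times, we arrive at a point of $\Omega_\theta(r/(4M_1))$ whose $\rho$-distance from $x$ is less than $4M_1s\,2^j=r$. This proves (C) for $r\le c\diam\Omega$, and hence for all $r\le\diam\Omega$ with a smaller $\eps$.
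\end{proof}

It remains to prove (J). Let $x,y\in\Omega_\theta(s)$ with $\rho(x,y)\le Ms$, and let $T=\max\{M_0,4A_2M\}s$. Constants may now depend on $M$. By Lemma \ref{lem:interior}, there is a curve $\gamma$ from $x$ to $y$ in $B_\rho(x,2A_2Ms)$. Choose a strictly positive $h\in\HH(B_\rho(x,5T))$. Write $\{x,y\}=\{p,p'\}$ with $h(p)\le h(p')$, normalize $h(p)=1$, and carry out the construction above at $p$.

Since (C) holds, Lemma \ref{lem:chain} links $p$ to $p'$ by a bounded number of points of $\gamma\subset B_\rho(p,T)$ with consecutive $\rho$-distances less than $b/(4A_2)$, the minimum of $t(\cdot)$. By Lemma \ref{lem:psi},
\[ u(p')\ge\psi(p')h(p')\ge\psi(p')\ge c_2 \]
for a constant $c_2\in(0,1)$. The probability that the process from $p'$ visits $\{u\le c_2/2\}$ and afterwards reaches $F$ within $V$ is at most $c_2/2$. So there is a curve in $V$ from $p'$ to a point $w\in F$ along which $u>c_2/2$.

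Let $z$ be a point of this curve. From any point of $F$, the process moves a distance $s/2$ no later than $\tau_\Omega$ with probability at least $1/2$. A path from $z$ that reaches $F$ alive and then does so has left $B(z,s/4)$ by time $\tau_\Omega$. Hence $1-k(z,s/4)\ge u(z)/2\ge c_2/4$. Furthermore, Lemma \ref{lem:link} with $r=s/2$ joins $w$ to $p$ in $\Omega_{1/2}(s/8)\cap B(p,s)$.

Thus $x$ and $y$ are joined by a curve of diameter at most $8T$ in $\Omega_\alpha(s/8)$, where $\alpha=1-c_2/4$. Since $\theta\le\theta_0\eta$, Proposition \ref{prop:improve} gives (J). This completes the proof of Theorem \ref{thm:CJ}, and of Theorem \ref{thm:main}.\qed

\section{Applications}\label{sec:app}

\subsection{The length metric and the capacity density condition}

We use the capacity density condition in its harmonic measure form: there is $C_0>1$ such that
\begin{equation}\tag{CDC}
k(x,C_0\delta(x))\ge C_0^{-1}\qquad\forall x\in\Omega .
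\end{equation}

\begin{proposition}\label{prop:T}
Let $X$ be geodesic and $\rho=d_\Omega$. Then \emph{(T)} holds in each of the following cases:
\begin{enumerate}
\item $\Omega$ is inner uniform.
\item $\Omega$ satisfies \emph{CDC}.
\item $X=\R^n$, $Z$ is generated by a symmetric uniformly elliptic operator in divergence form, and $\Omega$ is arbitrary.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) On an inner uniform domain, $d_\Omega\le C\rho_\Omega$ by \cite[Lemma 3.7]{LSC14}. As noted in \cite[Section 2]{BM19}, this needs only metric doubling.

(ii) If $\delta(z)>r$, then $d_\Omega(z,\cdot)\le r$ on $\overline B(z,r)$. So assume $\delta(z)\le r$. Let $z_0=z$, and let $z_{i+1}$ be the position of the process when it next leaves $B(z_i,\delta(z_i)/2)$. These steps exhaust $[0,\tau_\Omega)$, and during step $i$ we have $d_\Omega(z_i,Z_t)\le\delta(z_i)/2$. Steps that begin by time $\tau_{B(z,r)}$ have $\delta(z_i)\le2r$. Let $n(s)$ be the number of $i$ with $s/2<\delta(z_i)\le s$. Then the distances in Definition \ref{def:T} are at most $\sum_{j\ge0}2^{-j}r\,n(2^{1-j}r)$. By Markov's inequality, it suffices to show that $\EE_z[n(s)]\le C$ for $s\le2r$.

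Let $s/2<\delta(y)\le s$ and $s'=s/(100C_0C_H)$. Apply HIT with radius $s'$ along a geodesic from $y$ to a nearest point outside $\Omega$, and then apply CDC. We find that, with $\PP_y$-probability at least $c$, the interval $[0,\tau_\Omega]$ is covered by a bounded number $N$ of intervals on each of which the path has diameter less than $s/4$. A step counted by $n(s)$ has displacement greater than $s/4$, so on this event there are at most $N$ such steps. By the strong Markov property, $\PP_z(n(s)>lN)\le(1-c)^l$ for all $l$.

(iii) By \cite[Theorem 3.2.7]{Dav89}, the Dirichlet heat kernel of any domain is at most $Ct^{-n/2}\exp(-d_\Omega(x,y)^2/(Ct))$. Since $|x-y|\le d_\Omega(x,y)$, it follows that
\[ \EE_z[d_\Omega(Z_s,Z_t)^4;t<\tau_\Omega]\le C(t-s)^2,\qquad s<t. \]
Divide $[0,T]$ into $2^j$ equal intervals. Let $Y_j$ be the largest $d_\Omega$-increment of $Z$ over those intervals that end before $\tau_\Omega$. Then $\EE_z[Y_j]\le C2^{-j/4}\sqrt T$. By dyadic expansion and continuity, $d_\Omega(z,Z_t)\le\sum_jY_j$ for $t<T\wedge\tau_\Omega$. Also $\PP_z(\tau_{B(z,r)}\ge T)\le Cr^nT^{-n/2}$. Take $T$ to be a large multiple of $r^2$ and apply Markov's inequality.
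\end{proof}

\begin{corollary}\label{cor:CDC}
Suppose $\Omega$ satisfies \emph{CDC}. Then $\mathrm{BHP}(\rho)$ holds if and only if \eqref{eq:U} holds with $\delta$ in place of $\delta_\eta$. If $X$ is geodesic, the curves can be taken of length at most $A\rho(x,y)$. In that case $\mathrm{BHP}(d)$ holds if and only if $\Omega$ is uniform, and $\mathrm{BHP}(d_\Omega)$ holds if and only if $\Omega$ is inner uniform.
\end{corollary}

\begin{proof}
For $\eta<1/C_0$ we have $\delta\le\delta_\eta\le C_0\delta$. So the first assertion follows from Theorem \ref{thm:main} and Proposition \ref{prop:T}. In the proof of Theorem \ref{thm:CJ}(ii), a piece with index $j$ now lies in $\{\delta\ge cr_j\}$ and has diameter at most $Cr_j$. By loop erasure it can be replaced by a bounded number of geodesic segments of length less than $cr_j/2$. The new piece lies in $\{\delta\ge cr_j/2\}$ and has length at most $Cr_j$. Summing over $j$ gives the remaining assertions.
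\end{proof}

Simply connected planar domains satisfy CDC by Beurling's projection theorem. The bounded uniform ones are the quasidisks (\cite{MS79}). On the Sierpinski gasket and the planar Sierpinski carpet, it is well known that the diffusion from $x$ hits any given point $\xi$ before leaving $B(x,Cd(x,\xi))$ with probability bounded below. So every domain in these spaces satisfies CDC. This gives the examples in the Introduction.

\subsection{A capacitary criterion and stability}

In this subsection $X$ is a geodesic Dirichlet space with VD and w-HKE($\Psi$). Let $B$ be a ball of radius at most $\frac1{100}\diam X$, with Green function $g_B$, and let
\[ \mathrm{Cap}_B(E)=\inf\{\e(f,f):f\in\F^0(B),\ f\ge1\text{ q.e.\ on }E\}. \]
By \cite[Section 5]{BCM} (see also \cite[Section 4]{BM19}), there is $L\ge10$ such that
\begin{equation}\label{eq:green}
g_B(x,y)\asymp\mathrm{Cap}_B(B(x,s))^{-1}\quad\text{if }B(x,Ls)\subset B\text{ and }s/2\le d(x,y)\le s .
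\end{equation}
For $x\in\Omega$ and $0<Lr\le\frac1{100}\diam X$, let $r_j=2^{-j}r$ and $K_j=\{y\notin\Omega:r_j/2\le d(x,y)\le r_j\}$. Define the Wiener sum
\[
\mathcal W(x,r)=\sum_{j\ge0}\frac{\mathrm{Cap}_{B(x,Lr)}(K_j)}{\mathrm{Cap}_{B(x,Lr)}(B(x,r_j))}.
\]

\begin{lemma}\label{lem:wiener}
We have $k(x,r)\le C\,\mathcal W(x,r)$ and $k(x,Lr)\ge c\min\{1,\mathcal W(x,r)\}$.
\end{lemma}

\begin{proof}
We use the second moment argument known from Wiener's test. Let $B=B(x,Lr)$, $E_j=\{\sigma_{K_j}<\tau_B\}$ and $u_j(y)=\PP_y(E_j)$. The function $u_j$ is the Green potential of a measure on $K_j$ of mass $\mathrm{Cap}_B(K_j)$. By \eqref{eq:green}, $P:=\sum_ju_j(x)\asymp\mathcal W(x,r)$. The first inequality follows, since $k(x,r)\le P$.

We claim that $u_j\le Cu_j(x)$ on $K_i$ if $|i-j|\ge3$. For $i\ge j+3$ this is EHI in $B(x,r_j/2)$. For $i\le j-3$ it suffices, by the strong Markov property, to consider $y$ with $d(x,y)=2r_j$. By EHI, $u_j\ge u_j(y)/C_H$ on $\overline B(y,r_j/4)$. This ball is reached from $x$ within $B$ with probability at least $c$, so $u_j(x)\ge cu_j(y)$.

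Hence $\PP_x(E_i\cap E_j)\le Cu_i(x)u_j(x)$ for $|i-j|\ge3$. By the Cauchy-Schwarz inequality,
\[ k(x,Lr)\ge\PP_x\Big(\bigcup_jE_j\Big)\ge\frac{P^2}{5P+CP^2}.\qedhere \]
\end{proof}

\begin{corollary}\label{cor:stable}
Let $\Omega$ be any domain and let $\rho\in\{d,\rho_\Omega\}$.
\begin{enumerate}
\item There is $w_0>0$, depending only on the space, such that the following holds for each $w\in(0,w_0]$. The domain satisfies $\mathrm{BHP}(\rho)$ if and only if, for some $A\ge100L$, any $x,y\in\Omega$ are joined by a curve $\gamma\subset\Omega$ with $\diam\gamma\le A\rho(x,y)$ and
\[ \mathcal W\big(z,A^{-1}\min\{\rho(x,z),\rho(z,y)\}\big)\le w\qquad\forall z\in\gamma\setminus\{x,y\}. \]
\item Let $(\e',\F)$ be a second such Dirichlet form on $L^2(X,\mu)$, with $\e'(f,f)\asymp\e(f,f)$ for $f\in\F$. Then $\Omega$ satisfies $\mathrm{BHP}(\rho)$ for $\e$ if and only if it does so for $\e'$.
\end{enumerate}
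\end{corollary}

\begin{proof}
By Lemma \ref{lem:wiener}, $\mathcal W(z,r)\le w_0$ implies $\delta_{1/2}(z)\ge r$ if $w_0$ is small. Conversely, $\delta_\eta(z)\ge Lr$ implies $\mathcal W(z,r)\le w$ if $\eta$ is small in terms of $w$. So (i) follows from Theorem \ref{thm:main}. For (ii), use the same $L$ for both forms. Their Wiener sums are then comparable, and (i) applies.
\end{proof}

In $\R^n$ this covers all symmetric uniformly elliptic operators in divergence form with measurable coefficients. By Proposition \ref{prop:T}(iii), it holds there for $\rho=d_\Omega$ as well. It is an analogue of the theorem of Littman, Stampacchia and Weinberger (\cite{LSW63}) that these operators have the same regular boundary points.

\subsection{A domain that is not John}

Finally, we show that without CDC the boundary Harnack principle does not imply the John condition, even up to polar sets. Let $Z$ be Brownian motion in $\R^n$, $n\ge3$, and let $D$ be the unit ball. Choose points $x_i\in D$, with no accumulation point in $D$, such that $\inf_i|z-x_i|=o(1-|z|)$ as $|z|\to1$. Choose disjoint balls $B(x_i,a_i)$ with $a_i\le(1-|x_i|)/2$, and radii $0<\eps_i\le a_i/4$ with $\sum_i(\eps_i/a_i)^{n-2}\le1/4$. Let
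\[ \Omega=D\setminus\bigcup_i\overline B(x_i,\eps_i). \]
Then $\delta(z)=o(1-|z|)$ as $|z|\to1$. So neither $\Omega$ nor any domain that differs from it by a polar set is John.

If $z\in D$ lies in none of the balls $B(x_i,2\eps_i)$, the probability of ever hitting a removed ball is at most
\[ \sum_i(\eps_i/|z-x_i|)^{n-2}\le\tfrac14+2^{2-n}\le\tfrac34 . \]
Hence $\delta_{3/4}(z)\ge1-|z|$ for such $z$.

Given $x,y\in\Omega$, take a uniform curve from $x$ to $y$ in $D$. Treat the finitely many balls $\overline B(x_i,2\eps_i)$ that it meets in order. If $w,w'$ are its first and last points in such a ball, replace the arc between them as follows. Move radially from $w$ to the sphere about $x_i$ of radius
\[ \min\big\{2\eps_i,\ \max\{|w-x_i|,|w'-x_i|\}+|w-w'|\big\}, \]
then along a shortest arc of that sphere, and then radially to $w'$. The new arc has diameter at most $C|w-w'|$. If $w$ and $w'$ lie on $\partial B(x_i,2\eps_i)$, so does the whole arc, and $\delta_{3/4}(z)\ge1-|z|\ge c(1-|w|+\eps_i)$ on it. Otherwise $w=x$ or $w'=y$, and $\delta(z)\ge c\min\{|z-x|,|z-y|\}$ on it. The new curve therefore satisfies \eqref{eq:U} with $\eta=3/4$ and $\rho=d$. By Theorem \ref{thm:main}, $\Omega$ satisfies $\mathrm{BHP}(d)$.

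\end{document}
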